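\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newcommand{\bO}{\mathbf O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Simple homotopy invariance of configuration spaces of closed manifolds at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed smooth or PL manifold of dimension at least six, with arbitrary fundamental group, and let $F(M,k)$ be its configuration space of $k$ points. We prove that, for every $k$ and every odd prime $p$, the $p$-completion of the universal cover of $F(M,k)$ is determined by the simple homotopy type of $M$. The equivalences respect deck transformations, permutations and the maps that forget points. If the Whitehead group of $\pi_1M$ vanishes, ordered and unordered configuration spaces are therefore homotopy invariants of $M$ at all odd primes.
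\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$, smooth or PL, and let
\[F(M,k)=\{(x_1,\dots,x_k)\in M^k : x_a\neq x_b \text{ for } a\neq b\}\]
be its configuration space of $k$ points. A homotopy equivalence $N\to M$ need not be injective, so it does not act on configurations. The basic problem is to decide how much of $M$ is needed to recover the homotopy type of $F(M,k)$.

Most positive answers concern simply connected manifolds. Levitt \cite{Le} proved that $F(M,2)$ is a homotopy invariant when $M$ is $2$-connected. Lambrechts and Stanley \cite{LaS} gave a rational model in that case, and Cordova Bulens \cite{CB} extended it to simply connected manifolds of even dimension. Idrissi \cite{I1} and Campos and Willwacher \cite{CW} obtained real homotopy invariance for all $k$. The closest integral result is Idrissi's recent theorem \cite{I2}, which builds on a two-point theorem of Schultz. For $c$-connected smooth manifolds it gives the invariance of $F(M,k)$ for $k\le c$, and of a Postnikov truncation for all $k$. Cirici and Horel \cite{CH} treat certain algebraic varieties at large primes.

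For general fundamental groups, the loop space \cite{Le} and the stable homotopy type \cite{AK,Ma} of $F(M,k)$ are homotopy invariants. The homotopy type itself is not, as Longoni and Salvatore \cite{LoS} showed with two lens spaces. Those lens spaces are not \emph{simple} homotopy equivalent, and Naef and Safronov \cite{NS} have related configurations of two points to Whitehead torsion. One is led to ask whether the simple homotopy type of $M$ determines its configuration spaces.

We prove that it does at odd primes, for $n\ge6$ and every fundamental group. Precisely, \emph{if $N$ and $M$ are simple homotopy equivalent and $p$ is odd, then the universal covers of $F(N,k)$ and $F(M,k)$ have equivariantly equivalent $p$-completions for all $k$} (see Theorem \ref{T:main}). In particular the mod $p$ cochain algebras of all covers of the unordered configuration spaces agree (see Corollary \ref{C:cochains}). For groups with vanishing Whitehead group we obtain homotopy invariance (see Corollary \ref{C:Wh}). We prove nothing of this kind at the prime $2$.

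The starting point is the observation, due to Raptis (see the introduction of \cite{I2}), that cell-like maps preserve configuration spaces. We use a weaker notion: sequences of maps that are mod $p$ homology equivalences at smaller and smaller scales. Section \ref{S:acyclic} gives the obstruction to finding such sequences. Section \ref{S:padic} shows that this obstruction factors through $L$-theory over the $p$-adic integers, where $E_8$ is hyperbolic and the Witt group is killed by $4$. Section \ref{S:conf} shows that the sequences act on $p$-completed configuration spaces. In Section \ref{S:main} we push the obstruction into the collar of a hypersurface. There it acts by an automorphism whose fourth power is trivial and which is the identity on mod $p$ homology. For odd $p$ such an automorphism is trivial.

Section \ref{S:acyclic} is a controlled form of the homology surgery of Cappell and Shaneson \cite{CS} and Vogel \cite{V}. Two other works influenced the approach. Dranishnikov, Ferry and Weinberger \cite{DFW} kill certain $L$-theory classes by cell-like maps, and Krannich and Kupers \cite{KK} show that framed configuration spaces fail to detect certain exotic spheres.

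\section{Basic notions}

This section fixes notation and states the standard results that we use. Manifolds are PL, $p$ is a prime, and $\Z_p$ is the ring of $p$-adic integers.

\subsection{The diagram of configuration spaces}\label{s:diagram}

Let $\pi$ be a group. Let $\mathcal I$ be the category of free $\pi$-sets with finitely many orbits and equivariant injections. A manifold $Y$ without boundary, with a principal $\pi$-cover $\wt Y$, defines a presheaf on $\mathcal I$ that sends $S$ to the space of equivariant injections $S\to\wt Y$. Its value on $\pi\times\{1,\dots,k\}$ is
\[\wt F(Y,k)=\wt Y^k\setminus\Delta,\]
where $\Delta$ consists of the tuples with two entries in the same orbit. If $\wt Y$ is the universal cover and $\dim Y\ge3$, this is the universal cover of $F(Y,k)$. Its quotient by $\pi\wr\mathfrak S_k$ is the unordered configuration space.

Let $\mathcal V$ be the $\infty$-category of presheaves on $\mathcal I$ with values in spaces local for $H_*(-;\Fp)$. It is symmetric monoidal under localized Day convolution. We write $\wh F(Y)\in\mathcal V$ for the localization of the presheaf above, using the interior if $Y$ has a boundary. On simply connected spaces, localization is $p$-completion \cite{BK}.

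We use the following description of algebras \cite{AFT}. Suppose that each open interval $O\subset\R$ is assigned an object $\mathcal F(O)$, with associative products $\bigotimes_i\mathcal F(O_i)\to\mathcal F(O)$ for disjoint $O_i\subset O$.
\begin{itemize}
\item If all inclusions of intervals give equivalences, $\mathcal F$ is an associative algebra.
\item If this is required only when both intervals contain $0$ or neither does, $\mathcal F$ is a pair of algebras with a pointed bimodule.
\item The latter structure on a closed half-line is an algebra with a pointed module.
\end{itemize}
Thus $A(W)=\wh F(W\times\R)$ is an algebra for each closed $W$. If $M=U\cup_WV$, then excision for factorization homology \cite{AF} gives
\begin{equation}\label{e:glue}
\wh F(M)\simeq\wh F(U)\otimes_{A(W)}\wh F(V).
\end{equation}

\subsection{Geometric modules}

Let $Y$ be a compact connected polyhedron with fundamental group $\pi$ and a character $w\colon\pi\to\{\pm1\}$. For a manifold, $w$ is the orientation character. Lift a PL path metric to the universal cover $\wt Y$. A \emph{geometric module} over a commutative ring $R$ is the free $R$-module on an object of $\mathcal I$ whose elements are placed equivariantly at points of $\wt Y$. The \emph{radius} of an equivariant linear map is the largest distance between basis elements joined by a nonzero matrix entry.

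We work with sequences indexed by $j\in\mathbb N$, and identify two sequences that agree for large $j$. The word ``bounded'' and the symbol $O(\cdot)$ are always uniform in $j$. A \emph{scale} is a sequence $r=(r_j)$ of positive integers tending to infinity. We have additive categories
\[\A_r(Y;R)\subset\B(Y;R).\]
The objects of both are the sequences of geometric modules, \emph{with no bound on the ranks}. Morphisms have radius $O(1/r_j)$ in the first and bounded radius in the second. Transposition, twisted by $w$, is an involution on both. We omit $R$ when $R=\Z$. Up to equivalence $\B(Y;R)$ depends only on $(\pi,w)$. We write $\bL$ for the quadratic $L$-spectrum \cite{R3}.

\begin{lemma}\label{L:homology}
Let $R=\Z$ or $\Z_p$. The $K$-theory and the $L$-theory of $\A_r(Y;R)$ are homology theories in $Y$, the second twisted by $w$. Their coefficient spectra are $\prod_j\mathbf K(R)/\bigoplus_j\mathbf K(R)$ and $\prod_j\bL(R)/\bigoplus_j\bL(R)$. In particular, for $r'\ge r$ the inclusion $\A_{r'}\subset\A_r$ induces equivalences on both.
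\end{lemma}

\begin{proof}
This is the usual argument of controlled algebra. The objects within distance $O(1/r)$ of a subpolyhedron define a Karoubi filtration, which gives excision for nonconnective $K$-theory and for $\bL^{-\infty}$ \cite{CP}.

Let $G$ be a PL homotopy, and let $G_s$ be its stage at time $s/r_j$. The functors
\[\bigoplus_{0\le s<r_j}(G_s)_*\qquad\text{and}\qquad\bigoplus_{0<s\le r_j}(G_s)_*\]
are isomorphic, by a bijection of bases of radius $O(1/r)$. Cancelling their common summand shows that the two ends of $G$ induce the same map on $K$- and $L$-groups.

Both theories commute with the products that occur for a point \cite{Ca,CP}, which identifies the coefficients. Since $R$ is a principal ideal domain, the negative $K$-groups and the reduced projective class group of $\A_r(Y;R)$ then vanish. Hence $\bL=\bL^{-\infty}$.
\end{proof}

Objects of equal rank are therefore stably isomorphic in $\A_r(Y)$. So an isomorphism or chain equivalence over $\B(Y;R)$ has a torsion in the cokernel of $K_1\A_r(Y;R)\to K_1\B(Y;R)$, and we call it \emph{simple} if this torsion vanishes. For $R=\Z$ or $\Z_p$ the notion depends only on $\pi$, by the lemma. For $R=\Z$ it is the usual one: we divide by signed permutations of bases. For a category with a functor to $\B(Y;R)$, we write $\bL^s$ for the $L$-theory in which duality maps must become simple.

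\subsection{Bounded surgery}

A $d$-dimensional \emph{quadratic complex} is a bounded chain complex $K$ with a quadratic refinement of a chain map $K\to K^{d-*}$. The fibre of this map is its \emph{boundary}. \emph{Surgery data} consist of a chain map $D\to K$ and a null-homotopy of the induced structure on $D$. The \emph{trace} is $J=K/D$, and the \emph{effect} $K'$ is the fibre of $J\to D^{d-*}$. Thus
\begin{equation}\label{e:trace}
J/K\simeq D[1],\qquad J/K'\simeq D^{d-*}.
\end{equation}
Every algebraic cobordism relative to the boundary is a trace \cite{R1,R3}.

We apply bounded surgery theory (\cite{FP}, \cite{HP}, \cite[Appendix C]{R3}) over the disjoint union of countably many copies of $\wt Y$. For $\A_r$ the metric of the $j$th copy is multiplied by $r_j$, and for $\B$ it is not rescaled. Let $Y$ be a compact $d$-manifold, put $m=\lfloor d/2\rfloor$, and let $g_j\colon X_j\to Y$ be degree one normal maps of pairs. We need three facts.

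\begin{itemize}
\item[(B1)] After fine subdivision, $g$ has a \emph{kernel} $K(g)$. It is a quadratic complex over $\A_r(Y)$ whose boundary is the kernel of $\partial g$. Normal cobordisms give algebraic cobordisms. The kernel of a composite is the sum of the kernels \cite{R1}.
\item[(B2)] Let $d\ge5$. Interior surgeries make $X$ boundedly simply connected at scale $r$ and put $K(g)$ in degrees $\ge m$. Surgery data with $D$ concentrated in degree $m$ can then be realized by surgeries on small framed $m$-spheres. For even $d$ this realizes the map $D\to K(g)$, and for odd $d$ also the null-homotopy. For even $d$, trivial surgeries on $(m-1)$-spheres add any hyperbolic form to $K(g)$.
\item[(B3)] The Whitehead theorem holds over $\B(Y)$. For cobordisms of dimension at least $6$, so do the surgery theorem with obstruction groups $L^s_*(\B(Y))$, Wall realization, and the $s$-cobordism theorem. The last gives product structures whose tracks in $\wt Y$ have bounded diameter.
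\end{itemize}

\section{Acyclic families}\label{S:acyclic}

From now on a compact manifold is connected, and each boundary component carries its fundamental group isomorphically. A sequence of homotopies with target $Y$ is \emph{bounded} if its tracks, lifted to $\wt Y$, have bounded diameter.

\begin{definition}
Let $X$ and $Y$ be compact $d$-manifolds. A \emph{family} $g\colon X\to Y$ is a sequence of PL maps of pairs $g_j$, with a bounded homotopy to one simple homotopy equivalence of pairs $g_0$.
\end{definition}

We identify fundamental groups and choose lifts to universal covers by means of $g_0$ and the homotopy. Composites of families are families. A bounded homotopy between families of closed manifolds is regarded as a family $X\times I\to Y\times I$.

Let $\Sigma$ be the class of morphisms of $\A_r(Y)$ that become isomorphisms in $\A_r(Y;\Fp)$ and simple isomorphisms in $\B(Y)$. Let
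\[\A'_r(Y)=\A_r(Y)[\Sigma^{-1}]\]
be the additive category obtained by inverting $\Sigma$ universally. It maps to $\A_r(Y;\Fp)$ and to $\B(Y)$. The class $\Sigma$ contains the identities and is closed under duality and triangular extensions. Hence every morphism of $\A'_r(Y)$ has the form $b\sigma^{-1}a$, with $a,b$ in $\A_r(Y)$ and $\sigma\in\Sigma$. Let $\E$ be the class of bounded complexes over $\A_r(Y)$ that are contractible over $\A'_r(Y)$ and have zero torsion over $\B(Y)$.

\begin{definition}
A family is \emph{$r$-acyclic} if its kernel lies in $\E$, and the same holds for its restriction to each boundary component.
\end{definition}

In particular, the $j$th map of an $r$-acyclic family is a mod $p$ chain equivalence whose inverse and homotopies have radius $O(1/r_j)$.

Let $\Gamma_r(Y)$ be the cobordism spectrum of quadratic complexes over $\A_r(Y)$ with boundary in $\E$ \cite[\S\S3, 13]{R3}. A null-cobordism in it is given by surgery data whose effect lies in $\E$. We have
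\begin{equation}\label{e:vogel}
\Gamma_r(Y)\simeq\bL^s(\A'_r(Y)).
\end{equation}
For rings, and without the torsion conditions, this is Vogel's theorem \cite{V}. For an additive category, the Verdier quotient by the cones of $\Sigma$ has a weight structure whose heart is generated by $\A'_r(Y)$ \cite{BS}, and its quadratic $L$-theory is that of the heart (see \cite{HS}). The torsion conditions change both sides by the same Rothenberg fibration, namely the one for the group of torsions of isomorphisms of $\A'_r(Y)$.

Define the obstruction spectrum
\[\bO_r(Y)=\fib\bigl(\Gamma_r(Y)\to\bL^s(\B(Y))\bigr).\]
If $r'\ge r$, an $r'$-acyclic family is $r$-acyclic, and there is a map $\bO_{r'}\to\bO_r$. The functors in the proof of Lemma \ref{L:homology} preserve simple isomorphisms, $\Sigma$ and $\E$. So the projection gives an equivalence $\bO_r(Y\times I)\simeq\bO_r(Y)$.

Suppose that a family $g$ is $r$-acyclic on the boundary. Its kernel is simply contractible over $\B(Y)$, so it defines a point
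\[o(g)\in\Omega^{\infty+d}\bO_r(Y).\]
A bounded homotopy relative to the boundary defines a path. If $g$ is $r$-acyclic, $o(g)$ has a canonical path to the base point. In particular, a bounded homotopy between $r$-acyclic families of closed manifolds has a \emph{class} in $\pi_{d+1}\bO_r(Y)$. This class is its obstruction as a family $X\times I\to Y\times I$, and it is additive under concatenation.

\begin{theorem}\label{T:surgery}
Let $g\colon X\to Y$ be a family of dimension $d\ge5$ that is $r$-acyclic on the boundary. Every path $c$ from $o(g)$ to the base point is represented, up to homotopy, by a bounded homotopy relative to the boundary from $g$ to an $r$-acyclic family.
\end{theorem}

\begin{proof}
By (B2), $g$ is normally cobordant to a map whose kernel $K$ lies in degrees $\ge m$. The image of $c$ in $\Gamma_r(Y)$ then gives surgery data $D\to K$ with effect $K'\in\E$. We first shorten $D$.

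\emph{Step 1: $K'$ may be put in degrees $\ge d-m-1$.}
Suppose that $K'$ lies in degrees $\ge i$, with $2i+2<d$. Its differential $\partial\colon K'_{i+1}\to K'_i$ has a right inverse $b\sigma^{-1}a$ over $\A'_r$, with $\sigma\colon Q\to Q'$ in $\Sigma$. Consider
\[\sigma'\colon K'_i\oplus Q\to K'_i\oplus Q',\qquad(x,y)\mapsto(\partial by,\ \sigma y-ax).\]
Its Schur complement is $\partial b\sigma^{-1}a=1$. So $\sigma'$ is invertible over $\A'_r$ and has the same torsion as $\sigma$. Hence $\sigma'\in\Sigma$.

Let $D'\in\E$ be the complex $\sigma'$, placed in degrees $i+1$ and $i$. The maps $(x,y)\mapsto by$ and $(x,y')\mapsto x$ form a chain map $D'\to K'$ that is split onto in degree $i$. The induced quadratic structure on $D'$ is null because $2i+2<d$. Surgery on $D'$ gives a complex of $\E$ in degrees $\ge i+1$, since the dual cells have degree at least $d-i-2$. The trace lies in $\E$, so the path in $\Gamma_r(Y)$ is unchanged. Repeat this until $2i+2\ge d$.

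\emph{Step 2: $D$ may be put in degrees $d-m-1,\dots,m$.}
Let $J$ be the cobordism from $K$ to $K'$ now obtained. It has dimension $d+1$. Algebraic surgery below the middle dimension in its interior puts it in degrees $\ge d-m$, without changing the homotopy class of the path. Then $J/K$ and $J/K'$ also lie in degrees $\ge d-m$, and \eqref{e:trace} gives the claim. For odd $d$ the single remaining module of $D$ is stably an object of $\A_r$, and trivial surgeries on $J$ make it an object.

\emph{Step 3: geometric realization.}
For odd $d$, apply (B2) to $D$. For even $d$, first do surgery on $D_{m-1}$. Since $K$ lies in degrees $\ge m$, this is a trivial surgery. Then apply (B2) to $D_m$. In the even case the choice of null-homotopy is irrelevant: two choices have effects with the same underlying complex, and define the same lagrangian over $\A'_r$.

We obtain a normal cobordism from $g$ to a map $g'\colon X'\to Y$ with kernel in $\E$. It represents the image of $c$ in $\Gamma_r(Y)$. By the Whitehead theorem, $g'$ is a simple homotopy equivalence over $\B(Y)$.

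\emph{Step 4: making the cobordism a product.}
Since $c$ is a path in the fibre $\bO_r(Y)$, the surgery obstruction of the cobordism in $L^s_{d+1}(\B(Y))$ vanishes. By (B3) we may turn it into an $s$-cobordism over $\B(Y)$. It now defines a path in $\Omega^{\infty+d}\bO_r(Y)$, which differs from $c$ by an element of $L^s_{d+2}(\B(Y))$. Wall realization removes this difference. The $s$-cobordism theorem identifies the cobordism with $X\times I$, with bounded tracks, and gives the required homotopy.
\end{proof}

Composition needs care, because the second map may stretch small sets. Let $h\colon Y\to Y'$ be a family, and let $\lambda_j\ge1$ be a Lipschitz constant for $h_j$. A family $g\colon X\to Y$ is \emph{fine for $(h,r)$} if it is $r'$-acyclic for a scale with $r'_j\ge\lambda_jr_j$.

\begin{lemma}\label{L:compose}
Let $h$ be $r$-acyclic on the boundary and let $g$ be fine for $(h,r)$. Then $hg$ is $r$-acyclic on the boundary and $o(hg)=o(h)$ in $\pi_d\bO_r(Y')$. If $h$ is $r$-acyclic, so is $hg$. Moreover, the product of an $r'$-acyclic family of closed manifolds with $\id_I$ is $r'$-acyclic.
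\end{lemma}

\begin{proof}
The functor $h_*$ sends $\A_{r'}(Y)$ to $\A_r(Y')$, and on $\B(Y)$ it is isomorphic to $(h_0)_*$. So it preserves $\Sigma$ and $\E$. The claims about $hg$ follow from $K(hg)\simeq K(h)\oplus h_*K(g)$.

For the last claim, divide $I$ into $r'_j$ equal intervals. The kernel of $g\times\id_I$ is the cone of a map between two sums of copies of $K(g)$, indexed by the edges and by the vertices. Both sums lie in $\E$, since the functors forming them preserve $\Sigma$ and simple isomorphisms.
\end{proof}

\section{A $p$-adic model of the obstruction}\label{S:padic}

Put
\[\bS(Y;R)=\fib\bigl(\bL(\A_r(Y;R))\to\bL^s(\B(Y;R))\bigr).\]
For $R=\Z$ or $\Z_p$, Lemma \ref{L:homology} shows that this does not depend on the scale. For a family of closed manifolds, $o(g)$ comes from a point $s(g)\in\Omega^{\infty+d}\bS(Y;\Z)$.

\begin{proposition}\label{P:factor}
The map $\bS(Y;\Z)\to\bO_r(Y)$ factors through $\bS(Y;\Z_p)$. The factorization is natural for changes of scale and for PL maps inducing isomorphisms on fundamental groups.
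\end{proposition}

Let $q=(p^{r_j})_j$. Let $\A^\flat_r(Y)\subset\B(Y)$ be the subcategory of morphisms $\alpha+q\beta$, with $\alpha$ in $\A_r(Y)$ and $\beta$ in $\B(Y)$. The proposition rests on the following form of Higman's linearization trick: a long arrow divisible by $q$ can be broken into short arrows divisible by $p$.

\begin{lemma}\label{L:paths}
The functor $\A_r(Y)\to\A'_r(Y)$ extends to an additive functor $\A^\flat_r(Y)\to\A'_r(Y)$ over $\B(Y)$. The extension preserves the involution and is natural in $Y$ and $r$.
\end{lemma}

\begin{proof}
Let $\ell=(\ell_j)$ be a sequence of nonnegative integers. A \emph{track} of length $\ell$ is a list $C=(C_0,\dots,C_\ell)$ of placements of one based module, in which every basis element moves by $O(1/r)$ at each step and by a bounded total distance. Let $S$ be the endomorphism of $\bigoplus_iC_i$ that sends $C_i$ identically to $C_{i+1}$ and $C_\ell$ to zero.

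The morphism $1-pS$ is the identity modulo $p$. Over $\B$ it is conjugate to an automorphism of radius zero, obtained by moving every $C_i$ back to $C_0$. So it lies in $\Sigma$. Let $t(C)\colon C_0\to C_\ell$ be the corner entry of $(1-pS)^{-1}$ in $\A'_r$. Its image in $\B$ is $p^\ell$ times the identity matrix. It has two further properties.
\begin{itemize}
\item[(i)] If one matrix $\theta$ defines maps $C_i\to C'_i$ of radius $O(1/r)$, uniformly in $i$, then $\theta\,t(C)=t(C')\,\theta$. Indeed $\theta$ commutes with $S$.
\item[(ii)] The operation $t$ respects sums, takes concatenation to composition and takes reversal to transposition. A stationary track has $t(C)=p^\ell$. This follows by inverting block triangular matrices.
\end{itemize}

Let $\beta\colon P\to Q$ be a morphism of $\B$ and let $\ell\ge r$. There are a track $C$ of length $\ell$ and morphisms $u\colon P\to C_0$, $v\colon C_\ell\to Q$ of $\A_r$ with $vu=\beta$ as matrices. To see this, take one basis element for each nonzero entry of $\beta$ and move it from the source to the target. We claim that
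\[[\beta]_\ell=v\,t(C)\,u\]
depends only on $\beta$ and $\ell$. By subtraction it suffices to show that it vanishes when $vu=0$.

By (i) we may replace each basis element $c$ of $C$ by copies indexed by the pairs $(x,y)$ of basis elements with $u_{cx}\neq0\neq v_{yc}$. We may also move the ends of each copy to the positions of $x$ and $y$. Then $v\,t(C)\,u$ is determined by a formal integer combination $\omega$ of paths with $\ell$ steps, each running from a basis element of $P$ to one of $Q$. By (i) repeated paths can be merged, so the dependence on $\omega$ is additive.

If $vu=0$, then $\omega$ is a sum of differences $\gamma-\gamma'$ of paths with the same ends. The space $\wt Y$ is simply connected and cocompact, so paths of bounded length with the same ends are homotopic through paths of bounded length. Hence there is a finite chain $\gamma=\gamma_0,\dots,\gamma_N=\gamma'$ of paths with $\ell$ steps of size $O(1/r)$ and bounded total length, in which consecutive paths are $O(1/r)$ apart. All constants are uniform, although $N$ need not be. Write
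\[\gamma-\gamma'=\sum_{a<N}\gamma_a-\sum_{a<N}\gamma_{a+1}.\]
This expresses $\omega$ as a difference of two combinations that are termwise $O(1/r)$ apart. They define tracks, since ranks may be unbounded, and they give the same morphism by (i). This proves the claim.

Now $[\beta]_\ell$ is additive and commutes with composition by morphisms of $\A_r$. Applying (i) and (ii) to the track of composable pairs of paths, and to stationary tracks, we get
\[[\beta']_{\ell'}[\beta]_\ell=[\beta'\beta]_{\ell+\ell'},\qquad[\beta]_{\ell+e}=p^e[\beta]_\ell,\qquad[\alpha]_\ell=p^\ell\alpha\quad(\alpha\text{ in }\A_r).\]
Send $\alpha+q\beta$ to $\alpha+[\beta]_r$. This is well defined: if $\alpha+q\beta=0$, then $\beta$ lies in $\A_r$ and $[\beta]_r=q\beta$. The first two formulas show that it is a functor, and the second gives compatibility with a change of scale. Reversing tracks and pushing them forward gives the remaining assertions.
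\end{proof}

\begin{proof}[Proof of Proposition \ref{P:factor}]
Write $\Z/q$ for coefficients $\Z/p^{r_j}$ in the $j$th term. Then
\[\A^\flat_r(Y)=\B(Y)\times_{\B(Y;\Z/q)}\A_r(Y;\Z/q),\]
and $\B(Y)\to\B(Y;\Z/q)$ is onto on morphisms. Quadratic $L$-theory satisfies excision for such Milnor squares \cite[\S6.3]{R2}; the patching argument given there for rings applies to additive categories. The condition on decorations is that the one on the pullback be the preimage, and the one on the opposite corner the image, of those on the two other corners. Our decorations satisfy it. Hence
\[\fib\bigl(\bL^s(\A^\flat_r(Y))\to\bL^s(\B(Y))\bigr)\simeq\bS(Y;\Z/q).\]
The left side maps to $\bO_r(Y)$ by Lemma \ref{L:paths} and \eqref{e:vogel}. The right side receives a map from $\bS(Y;\Z_p)$ by reduction. All these maps are natural and commute with the maps from $\bS(Y;\Z)$.
\end{proof}

\begin{proposition}\label{P:odd}
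Let $p$ be odd.
\begin{enumerate}
\item The homotopy groups of $\bS(Y;\Z_p)$ are killed by $4$.
\item Let $V$ be a compact $n$-manifold with connected boundary $W$ and $\pi_1W\cong\pi_1V$. Then the map
\[\pi_n\bigl(\bS(V;\Z),\bS(W;\Z)\bigr)\to\pi_n\bigl(\bS(V;\Z_p),\bS(W;\Z_p)\bigr)\]
is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Tensoring with symmetric forms makes the groups in (1) modules over the Witt ring of $\Z_p$. Since $-1$ is a sum of two squares in $\Z_p$, we have $\langle1,1\rangle\cong\langle-1,-1\rangle$. So $4=0$ in that ring.

In (2), $\bL^s(\B(W;R))\to\bL^s(\B(V;R))$ is an equivalence. By Lemma \ref{L:homology} and Poincar\'e duality in $L$-theory \cite[\S16 and Appendix A]{R3}, the relative group is naturally
\[H^0\Bigl(V;\ \prod_j\bL(R)\Big/\bigoplus_j\bL(R)\Bigr).\]
It therefore suffices to show that $\bL(\Z)\to\bL(\Z_p)$ is null.

The target has homotopy groups $W(\Fp)$ in degrees divisible by $4$, and zero otherwise. In particular it is $2$-local. The map is zero on homotopy groups, because $E_8$ has rank $8$ and determinant $1$ and so is hyperbolic over $\Z_p$. After localization at $2$ it is a map of modules over the symmetric $L$-spectrum of $\Z$, and hence over $H\Z_{(2)}$ \cite{TW}. Such a map that vanishes on homotopy groups is determined by classes in $\operatorname{Ext}(L_i(\Z)_{(2)},L_{i+1}(\Z_p))$. These groups vanish, since both spectra have homotopy only in even degrees.
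\end{proof}

\section{Acyclic families and configuration spaces}\label{S:conf}

Let $W$ and $W'$ be closed manifolds of dimension $n-1\ge2$.

\begin{theorem}\label{T:conf}
An $r$-acyclic family $g\colon W'\to W$ induces an equivalence of algebras $\wh g\colon A(W')\to A(W)$, which is unchanged when $r$ is decreased. The identity induces the identity. Moreover:
\begin{enumerate}
\item If $g$ is boundedly homotopic to the identity, then $\wh g$ is the identity on mod $p$ homology.
\item If $g$ is the boundary of an $r$-acyclic family $V'\to V$, then there is an equivalence of modules $\wh F(V')\to\wh F(V)$ over $\wh g$.
\item If $a$ and $b$ are the ends of an $r$-acyclic family $W'\times I\to W\times I$, then $\wh a\simeq\wh b$ as algebra maps.
\item If $h$ is $r$-acyclic and $g$ is fine for $(h,r)$, then $\wh{hg}\simeq\wh h\,\wh g$.
\end{enumerate}
\end{theorem}

We treat the closed case and the cases with boundary together. In the closed case multiply by $\R$. Otherwise attach infinite collars and extend the maps as products. We get maps $g_j\colon X\to Y$ of open $n$-manifolds. They commute with height functions to $\R$ or to a half-line; in the cases with boundary the original manifold has height $0$. For a relatively open interval $O$, let $X_O$ and $Y_O$ be the parts with height in $O$. Let
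\[G_j\colon\wt X_O^k\to\wt Y_O^k\]
be the $k$th power of the lift of $g_j$.

Let $\mathcal X$ be the category of ind-objects of sequences of spaces. A map in $\mathcal X$ is an \emph{$H$-equivalence} if it induces an isomorphism of ind-objects on $H_*=H_*(-;\Fp)$.

Let $B$ run over the interiors of compact polyhedra in $\wt Y_O^k$. The constant sequences $B\setminus\Delta$ form an object $\mathfrak F_Y(O)$ of $\mathcal X$, with colimit $\wt F(Y_O,k)$. Define $\mathfrak F_X(O)$ in the same way.

Embed $Y$ piecewise linearly in a Euclidean space, with the collars embedded as products. For $y\in\wt Y^k$, let $\rho(y)$ be the least distance, in the maximum norm, between the images of two of its entries. This is a PL function with zero set $\Delta$. Put $B_\varepsilon=\{y\in B:\rho(y)>\varepsilon\}$, with $B_\varepsilon=B$ if $k\le1$. Define
\[Z_g(O)=\bigl((G_j^{-1}B_{\delta_j})_j\bigr)_{B,\delta},\]
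where $\delta$ runs over the positive sequences with $\delta_j\to0$ and $r_j\delta_j\to\infty$. Points with distinct images are distinct, and $G_j$ is at bounded distance from $G_0$. So inclusion and $G_j$ define maps
\begin{equation}\label{e:zigzag}
\mathfrak F_X(O)\xleftarrow{\ \alpha\ }Z_g(O)\xrightarrow{\ \beta\ }\mathfrak F_Y(O).
\end{equation}
All three terms are presheaves on $\mathcal I$ with products for disjoint intervals, and both maps respect these structures strictly.

\begin{lemma}\label{L:Heq}
The maps $\alpha$ and $\beta$ are $H$-equivalences. The isomorphism $\alpha_*\beta_*^{-1}$ is Poincar\'e dual to $G_0^*\colon H^*_c(\wt Y_O^k,\Delta)\to H^*_c(\wt X_O^k,\Delta)$.
\end{lemma}

\begin{proof}
Since $\rho$ is PL, the inclusion $B_{\delta_j}\subset B\setminus\Delta$ is a homotopy equivalence for large $j$. By acyclicity, $G_j$ is a mod $p$ chain equivalence whose inverse and homotopies have radius $O(1/r_j)$ in the target. If $B'\supset\overline B$, then an $O(1/r_j)$-neighbourhood of $B_{\delta_j}$ lies in $B'_{\delta_j/2}$ for large $j$. The chain inverse thus gives maps
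\[H_*(B_{\delta_j})\to H_*(G_j^{-1}B'_{\delta_j/2})\]
which invert $\beta_*$ as a map of ind-objects.

The map $G_j^{-1}B_{\delta_j}\to B_{\delta_j}$ is a proper degree one map of oriented manifolds. Its umkehr map is a right inverse of $\beta_*$, so it equals $\beta_*^{-1}$. Hence $\alpha_*\beta_*^{-1}$ is Poincar\'e dual to
\[G_j^*\colon H^*_c(B,B\cap\Delta)\to H^*_c(B'',B''\cap\Delta),\]
where $B''\subset\wt X_O^k$ contains $G_j^{-1}B$.

The $k$th power of any equivariant map sends $\Delta$ into $\Delta$. The homotopies from $g_j$ to $g_0$ are bounded, so one $B''$ contains the preimage of $B$ throughout all of them. For this $B''$ we have $G_j^*=G_0^*$. Thus $\alpha_*\beta_*^{-1}$ is a map of ind-systems of finite-dimensional vector spaces that does not depend on $j$. Its colimit is dual to the map in the statement. That map is an isomorphism, because $G_0$ is a proper homotopy equivalence of pairs.
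\end{proof}

\begin{lemma}\label{L:Lambda}
There is a functor $\Lambda$ from $\mathcal X$ to spaces that sends $H$-equivalences to equivalences. On ind-systems of constant sequences of finite complexes, it is naturally the $p$-completion of the colimit.
\end{lemma}

\begin{proof}
Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, and replace spaces by their singular sets. Let $T\mapsto\Fp T$ be the free affine space monad of \cite{BK}. For $T=(T_{i,j})$, where $i$ is the ind-variable, put
\[\Lambda T=\operatorname*{holim}_{[s]}\ \operatorname*{colim}_i\ \prod\nolimits_{\mathcal U}\Fp^{\,s+1}T_{i,j},\]
where the ultraproduct is over $j$ and the limit is over the cosimplicial resolution.

The homotopy category of simplicial vector spaces is that of nonnegatively graded vector spaces. So $H_*(\Fp T)$ is a functor of the augmented graded vector space $H_*(T)$, and the monad preserves $H$-equivalences. The term in degree $s$ is the part of augmentation $1$ of a simplicial vector space with homotopy groups $\operatorname{colim}_i\prod_{\mathcal U}H_*(\Fp^{\,s}T_{i,j})$. Hence $H$-equivalences induce equivalences in every degree.

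If $T_{i,j}=T_i$ has the homotopy type of a finite complex, the groups $H_*(\Fp^{\,s}T_i)$ are finite in each degree, so they equal their ultrapowers. We then recover the Bousfield--Kan resolution of $\operatorname{colim}_iT_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:conf}]
Products of $H$-equivalences are $H$-equivalences, and $p$-completion preserves finite products. So $\Lambda$ preserves finite products of the objects in \eqref{e:zigzag}. By Lemmas \ref{L:Heq} and \ref{L:Lambda}, it turns \eqref{e:zigzag} into an equivalence $\wh F(X_O)\simeq\wh F(Y_O)$ that is coherently compatible with the products. By Section \ref{s:diagram}, this gives $\wh g$ and proves (2). Decreasing $r$ restricts the range of $\delta$, which gives a map of zigzags, so $\wh g$ is unchanged. For the identity family, $\alpha=\beta$.

Projection to cosimplicial degree zero gives a natural map $H_*(\Lambda T)\to\operatorname{colim}_i\prod_{\mathcal U}H_*(T_{i,j})$. It is an isomorphism for the objects in \eqref{e:zigzag}, because $\wt F(Y_O,k)$ is simply connected. So (1) follows from Lemma \ref{L:Heq}.

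In (3) we obtain an equivalence of pointed bimodules from $A(W')$ to $A(W)$, over $\wh a$ on the left and $\wh b$ on the right. A pointed $(A_1,A_2)$-bimodule that is freely generated as a right module by its base point determines an algebra map $A_1\to\operatorname{End}_{A_2}(A_2)\simeq A_2$. This construction is natural in equivalences. For our two bimodules it gives the identity, so $\wh a\simeq\wh b$.

In (4), if $\rho(h_jy)>\delta_j$ then $\rho(y)>\delta_j/C\lambda_j$ for a constant $C$, and $r'_j\delta_j/\lambda_j\to\infty$. So $Z_{hg}$ includes into $Z_g$, formed at the scale $r'$. It also maps to $Z_h$ by $g$. These two maps commute with the maps of the three zigzags, which proves (4).
\end{proof}

\section{Simple homotopy invariance at odd primes}\label{S:main}

\begin{theorem}\label{T:main}
Let $f\colon N\to M$ be a simple homotopy equivalence of closed connected smooth or PL manifolds of dimension $n\ge6$. Identify their fundamental groups with $\pi$ by means of $f$, and let $p$ be an odd prime. Then $\wh F(N)\simeq\wh F(M)$ in $\mathcal V$. In other words, there are equivalences
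\[\wt F(N,k)^\wedge_p\simeq\wt F(M,k)^\wedge_p\qquad(k\ge0)\]
that are coherently compatible with the actions of $\pi\wr\mathfrak S_k$ and with forgetting points.
\end{theorem}

The inclusion $F(M,k)\hookrightarrow M^k$ is a product of forgetful maps, so its completion on universal covers is also an invariant. We record two further consequences before giving the proof.

\begin{corollary}\label{C:cochains}
Under these hypotheses, let $H$ be any subgroup of $\pi\wr\mathfrak S_k$. Then $\wt F(N,k)/H$ and $\wt F(M,k)/H$ have equivalent $E_\infty$-algebras of cochains over $\Fp$ and over $\Z_p$. If $H$ has finite index, their Sullivan models are equivalent over $\mathbb Q_p$.
\end{corollary}

\begin{proof}
The actions are free, and homotopy orbits preserve mod $p$ homology equivalences. So the two quotients are joined by a zigzag of such equivalences. For finite index they have finite type, and we may invert $p$ in the $\Z_p$-cochains.
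\end{proof}

\begin{corollary}\label{C:Wh}
If $\operatorname{Wh}(\pi)=0$, then Theorem \ref{T:main} and Corollary \ref{C:cochains} hold for every homotopy equivalence.
\end{corollary}

This applies for example to free groups, free abelian groups, the groups of order at most $4$, and torsion-free hyperbolic groups \cite{BLR}.

The next proposition shows that the $p$-adic obstruction on a hypersurface has no effect on configuration spaces.

\begin{proposition}\label{P:collar}
Let $p$ be odd, let $W$ be a closed manifold of dimension $n-1\ge5$, let $x\in\pi_n\bS(W;\Z_p)$, and let $r$ be a scale. There is a scale $r'\ge r$ with the following property. If two $r'$-acyclic families $a,b\colon W'\to W$ are joined by a bounded homotopy whose class in $\pi_n\bO_r(W)$ is the image of $x$, then $\wh a\simeq\wh b$.
\end{proposition}

\begin{proof}
We also write $x$ for its image at any scale, given by Proposition \ref{P:factor}. Theorem \ref{T:surgery} for $W\times I$ and Theorem \ref{T:conf}(3) give the following principle.
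\begin{itemize}
\item[$(*)$] Two $r$-acyclic families joined by a bounded homotopy of class zero in $\pi_n\bO_r(W)$ induce homotopic algebra maps.
\end{itemize}

Put $r^1=r$. For $i=1,\dots,4$ in turn, apply Theorem \ref{T:surgery} to the identity of $W$ at the scale $r^i$. It gives a bounded homotopy $\Psi_i$ of class $x$ from the identity to an $r^i$-acyclic family $\Phi_i$. Then choose $r^{i+1}$ so large that $r^{i+1}$-acyclic families are fine for $(\Psi_i,r^i)$ and for $(\Phi_i,r^i)$. Put $r'=r^2$ and $\varphi=\wh\Phi_1$.

The reverse of $\Psi_i$ followed by $\Psi_1$ has class zero at the scale $r$. So $\wh\Phi_i\simeq\varphi$ for all $i$, by $(*)$.

By Lemma \ref{L:compose}, the composite $\Phi_{i+1}\cdots\Phi_4$ is $r^{i+1}$-acyclic, and $\Psi_i\circ(\Phi_{i+1}\cdots\Phi_4\times\id_I)$ is a homotopy of class $x$ from it to $\Phi_i\cdots\Phi_4$. Concatenating these four homotopies joins the identity to $\Phi_1\Phi_2\Phi_3\Phi_4$. The total class is $4x$, which vanishes by Proposition \ref{P:odd}(1). By $(*)$ and Theorem \ref{T:conf}(4),
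\[\varphi^4\simeq\id.\]

Put $A=A(W)$ and $P=S^1\cup_4e^2$. The last homotopy defines a diagram of algebras indexed by the space $P$, with value $A$ and monodromy $\varphi$. For each $S\in\mathcal I$ it gives a fibration over $P$ with fibre $A(S)$. The monodromy is trivial on mod $p$ homology by Theorem \ref{T:conf}(1), and $P$ is $\Fp$-acyclic because $p$ is odd. So the inclusion of the fibre is a mod $p$ homology equivalence. As $A(S)$ is local, this inclusion has a retraction, and the fibration is trivial. Its space of sections is therefore $\operatorname{Map}(P,A(S))\simeq A(S)$.

Limits of algebras in $\mathcal V$ are computed objectwise. We have thus shown that the algebra map $\eta\colon\lim_PA\to A$ is an equivalence. It satisfies $\varphi\eta\simeq\eta$, so $\varphi\simeq\id$.

Finally, $\Psi_1\circ(a\times\id_I)$ is a homotopy of class $x$ from $a$ to $\Phi_1a$. Hence $\Phi_1a$ and $b$ are joined by a homotopy of class zero, and
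\[\wh b\simeq\wh{\Phi_1a}\simeq\varphi\,\wh a\simeq\wh a.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Triangulate $M$ and $N$. Let $U$ be a regular neighbourhood of the $2$-skeleton of $M$, let $W=\partial U$, and let $V$ be the closure of the complement. By general position, $U$, $V$ and $W$ all have fundamental group $\pi$. Since $f$ is simple and $n\ge6$, Wall's splitting theorem \cite[Theorem 12.1]{W} applies. After a homotopy we have $N=U'\cup_{W'}V'$, and $f$ restricts to simple homotopy equivalences of pairs
\[u\colon(U',W')\to(U,W),\qquad v\colon(V',W')\to(V,W),\]
with common boundary $e\colon W'\to W$. Regard these as constant families, and fix a scale $r$.

The kernel of $u$ is a null-homotopy of the image of $s(e)$ in $\bS(U;\Z)$. It defines an element of $\pi_n(\bS(U;\Z),\bS(W;\Z))$, which vanishes over $\Z_p$ by Proposition \ref{P:odd}(2). So there is a null-homotopy $c_U$ of $s(e)$ in $\bS(W;\Z_p)$ whose image in $\bS(U;\Z_p)$ is homotopic to the one given by $u$. Choose $c_V$ in the same way. The reverse of $c_U$ followed by $c_V$ is an element
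\[x\in\pi_n\bS(W;\Z_p).\]
Let $r'$ be the scale that Proposition \ref{P:collar} provides for $x$ and $r$. By Lemma \ref{L:homology}, the paths $c_U$ and $c_V$ lift to the scale $r'$ and keep their properties.

Map these paths to $\bO_{r'}(W)$ by Proposition \ref{P:factor}. Since $\dim W\ge5$, Theorem \ref{T:surgery} realizes them by bounded homotopies from $e$ to $r'$-acyclic families $a$ and $b$. The resulting homotopy from $a$ to $b$ has class $x$. By Proposition \ref{P:collar},
\[\wh a\simeq\wh b\colon A(W')\to A(W).\]

Attach the homotopy from $e$ to $a$ to the map $u$ as a collar. This gives a family $U'\to U$ with boundary $a$. Its obstruction in $\pi_n\bO_{r'}(U)$ is the loop formed by the kernel of $u$ and the image of $c_U$, and this loop is null by the choice of $c_U$. By Theorem \ref{T:surgery}, $a$ is the boundary of an $r'$-acyclic family $U'\to U$. In the same way, $b$ is the boundary of an $r'$-acyclic family $V'\to V$.

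Theorem \ref{T:conf}(2) now gives an equivalence of modules $\wh F(U')\simeq\wh F(U)$ over $\wh a$, and an equivalence $\wh F(V')\simeq\wh F(V)$ over $\wh b$. Since $\wh a\simeq\wh b$ as algebra maps, \eqref{e:glue} gives
\[\wh F(N)\simeq\wh F(U')\otimes_{A(W')}\wh F(V')\simeq\wh F(U)\otimes_{A(W)}\wh F(V)\simeq\wh F(M).\qedhere\]
\end{proof}

\section{Further questions}

The first question concerns the prime $2$. Theorem \ref{T:surgery}, Proposition \ref{P:factor} and Theorem \ref{T:conf} hold there, but the argument fails in two places. The Arf invariant survives in $L_2(\Z_2)$, and the space $S^1\cup_4e^2$ is not $\mathbb F_2$-acyclic. One would like to know which elements of $\pi_n\bS(M;\Z_2)$ are detected by configuration spaces.

Theorem \ref{T:main} treats one prime at a time. We do not know whether its equivalences can be assembled into an equivalence of universal covers localized away from $2$. For infinite $\pi$ these covers need not have finite type, so the usual arithmetic arguments do not apply directly.

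Finally, our proof does surgery on a hypersurface and uses Lipschitz constants of PL maps. It leaves open the dimensions $4$ and $5$, and topological manifolds without a PL structure.

\end{document}
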